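\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}

\newcommand*{\K}{\mathbb{K}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\IW}{{}^{I}W}
\newcommand*{\CI}{{}_{I}\mathcal{C}}
\newcommand*{\SI}{{}_{I}\mathcal{S}}
\newcommand*{\XI}{{}_{I}X}
\newcommand*{\HI}{{}_{I}\mathbb{H}}
\newcommand*{\cF}{\mathcal{F}}
\newcommand*{\cG}{\mathcal{G}}
\newcommand*{\bfm}{\mathbf{m}}
\newcommand*{\bfc}{\mathbf{c}}
\newcommand*{\id}{\mathrm{id}}
\newcommand*{\triv}{\mathrm{triv}}
\newcommand*{\LL}{\mathrm{LL}}
\newcommand*{\HR}{\mathrm{HR}}
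\newcommand*{\ul}{\underline}
\newcommand*{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\grk}{grk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Parity}{Parity}

\title[One-sided singular Soergel bimodules]{One-sided singular Soergel bimodules for arbitrary parabolic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the classification of one-sided singular Soergel bimodules and their comparison with parity sheaves need no hypothesis on the parabolic subgroup, not even finiteness.
Over the real numbers we also prove the analogue of Soergel's conjecture.
Hence all spherical parabolic Kazhdan-Lusztig polynomials have non-negative coefficients.
\end{abstract}
\maketitle

\section{Introduction}
Let $\mathcal{H}$ be the Hecke algebra of a Coxeter system $(W,S)$.
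Soergel~\cite{Soe} categorified $\mathcal{H}$ by bimodules over the symmetric algebra $R$ of a reflection faithful representation $V$, and Abe~\cite{Abe21} found a version $\mathcal{S}$ of this category which works for much more general realizations.
For the Weyl group of a Kac-Moody group, $\mathcal{S}$ is equivalent to the category of parity sheaves~\cite{JMW} on the flag variety.
Over $\R$, Elias-Williamson~\cite{EW14} proved Soergel's conjecture that the indecomposable objects give the Kazhdan-Lusztig basis.
The positivity of Kazhdan-Lusztig polynomials is a consequence.

A subset $I\subset S$ determines a subgroup $W_I$, a subalgebra $\mathcal{H}_I$ and the spherical module $\mathcal{M}_I = \triv_I\otimes_{\mathcal{H}_I}\mathcal{H}$.
For finite $W_I$, Williamson~\cite{Wil11} categorified this module in Soergel's setting.
Abe~\cite{Abe23} introduced a category $\SI$ of one-sided singular Soergel bimodules for realizations.
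He proved that it categorifies $\mathcal{M}_I$ under three hypotheses:
\begin{itemize}
\item $W_I$ is finite.
\item $R\simeq\bigoplus_{w\in W_I}R^{W_I}(-2\ell(w))$ over $R^{W_I}$.
\item The roots of distinct reflections in $W_I$ are pairwise linearly independent over the residue field.
\end{itemize}
His comparison with parity sheaves requires the torsion primes of the Levi subgroup to be invertible.
The later two-sided theory~\cite{Abe24} assumes that $W_I$ is finite, that it acts faithfully, and that its torsion primes are invertible.
Also for finite $W_I$, light leaves bases were constructed by Elias-Ko-Libedinsky-Patimo~\cite{EKLP} and Fell~\cite{Fell}, and Hodge theory was developed by Patimo~\cite{Pat}.
Lanini~\cite{Lan} gave a categorification by sheaves on moment graphs under a GKM condition.

On the other hand, $\mathcal{M}_I$ and its Kazhdan-Lusztig basis are defined for every $I$~\cite{Deo}.
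The coefficients $m_{y,x}$ of this basis are the spherical parabolic Kazhdan-Lusztig polynomials (Deodhar's case $u = -1$).
They are ordinary Kazhdan-Lusztig polynomials if $W_I$ is finite, and for Kac-Moody Weyl groups they can be studied geometrically~\cite{Deo,KT}.
Libedinsky-Williamson proved positivity for the other family of parabolic polynomials, the anti-spherical one, for all $W$ and $I$.
This also follows from the recent work of Xie-Zhou~\cite{XZ}.
Positivity of $m_{y,x}$ without the finiteness of $W_I$ is expected, but not proved, in the remarks after \cite[Theorem~1.1]{LW}.
Two questions therefore remain.
\begin{enumerate}
\item Does $\SI$ still work for infinite $W_I$, for non-faithful actions and at torsion primes?
\item If so, do its indecomposable objects over $\R$ give the Kazhdan-Lusztig basis of $\mathcal{M}_I$?
\end{enumerate}
We answer both affirmatively.
Bimodules which are singular on both sides are not treated here.

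Let us state the results.
Let $\K$ be a complete local noetherian domain, for example a field, and $V$ a realization over $\K$ to which the theory of $\mathcal{S}$ in \cite{Abe21} applies.
Let $I$ be \emph{any} subset of $S$.
The definition of $\SI$ is that of \cite{Abe23}, and we recall it in Section~\ref{sec:sing}.

\begin{thm}[Theorem~\ref{thm:class}, Theorem~\ref{thm:cat}]
\begin{enumerate}
\item Up to shift, the indecomposable objects $B(x)$ of $\SI$ are parametrized by $x\in W_I\backslash W$.
\item The character map is an isomorphism $[\SI]\simeq\mathcal{M}_I$ of right $\mathcal{H}$-modules.
\item Morphism spaces in $\SI$ are graded free, and Soergel's formula for their graded ranks holds.
\end{enumerate}
\end{thm}

\begin{thm}[Theorem~\ref{thm:equiv}]
If $V$ comes from a Kac-Moody group $G$, then equivariant cohomology is an equivalence $\Parity_B(P_I\backslash G)\simeq\SI$ which respects the right actions of the Hecke category.
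\end{thm}

This covers parabolic subgroups of infinite type.
It also covers, for instance, the affine Grassmannian of type $E_8$ in characteristics $2$, $3$ and $5$.

\begin{thm}[Theorem~\ref{thm:hodge}, Corollary~\ref{cor:pos}]
Let $(W,S)$ and $I$ be arbitrary and let $V$ be the real realization of Section~\ref{sec:hodge}.
Then the characters of the $B(x)$ form the Kazhdan-Lusztig basis of $\mathcal{M}_I$, and $B(x)\otimes_R\R$ satisfies the hard Lefschetz theorem and the Hodge-Riemann relations.
In particular $m_{y,x}\in\Z_{\ge0}[v]$.
\end{thm}

As another application, the inequalities of Bj\"orner-Ekedahl~\cite{BE} hold in every parabolic quotient of every Coxeter group (Corollary~\ref{cor:top}).

The proofs in \cite{Abe23,Abe24} pass to the regular case through the left adjoint $R\otimes_{R^{W_I}}(\cdot)$ of the restriction functor.
We cannot use this functor.
Instead we use the fact that every right $R$-linear map between objects supported on the same single coset is a morphism.
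This supplies enough morphisms to adapt the light leaves of Libedinsky~\cite{Lib}, in the form given in \cite{Abe21}.
Section~\ref{sec:hodge} follows the strategy of \cite{EW14}, which goes back to de Cataldo and Migliorini.
The steps of \cite{EW14,Pat} which rest on Rouquier complexes and on \cite{Wil11} are replaced by direct arguments.

\section{Singular Soergel bimodules}\label{sec:sing}
\subsection{Notation}
Let $(W,S)$ be a Coxeter system with $S$ finite.
We write $e$, $\ell$ and $\le$ for its unit, length function and Bruhat order.
Let $(V,\{\alpha_s\},\{\alpha_s^\vee\})$ be a realization~\cite[Definition~3.1]{EW16} over a complete local noetherian domain $\K$.
As in \cite{Abe21}, each $\alpha_s\in V$ is non-zero and each $\alpha_s^\vee\colon V\to\K$ is onto.
Put $R = S(V)$ with $\deg V = 2$, and let $Q$ be the localization of $R$ at all non-zero homogeneous elements.
Put $\partial_s(f) = (f - s(f))/\alpha_s$ and choose $\delta_s\in V$ with $\partial_s(\delta_s) = 1$.
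Then $R = R^s\oplus R^s\delta_s$.
The module $R(n)$ is generated in degree $-n$ and has graded rank $\grk R(n) = v^n$.
Graded free modules have finite rank.
Since $\K$ is local, their direct summands are graded free.

Fix any $I\subset S$.
Let $\IW$ be the set of minimal representatives of $W_I\backslash W$.
The projection $\pi\colon W\to\IW$ preserves the order~\cite[Proposition~2.5.1]{BB}.
Put $x\cdot w = \pi(xw)$ for $x\in\IW$ and $w\in W$.
For $s\in S$, Deodhar's lemma says that either $x\cdot s = xs$, or else $x\cdot s = x$ and $xs = tx > x$ for some $t\in I$.
A subset $A$ of $W$ or of $\IW$ is closed if $y\le x\in A$ implies $y\in A$.

\subsection{A category}
\begin{defn}
An object of $\CI$ is a graded $(R^{W_I},R)$-bimodule $M$, finitely generated and torsion-free over $R$, together with a decomposition
\[
M_Q = M\otimes_RQ = \bigoplus_{x\in\IW}M_Q^x
\]
into graded $Q$-modules such that $fm = mx^{-1}(f)$ for $f\in R^{W_I}$ and $m\in M_Q^x$.
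Morphisms are right $R$-linear maps which preserve the decompositions.
\end{defn}
Such maps are automatically left $R^{W_I}$-linear.
We write $\Hom$ for morphisms of degree zero and $\Hom^\bullet$ for the direct sum over all degrees.
Isomorphisms and direct summands always refer to degree zero.
(In \cite{Abe21,Abe23} the full field of fractions is used for $Q$.
This makes no difference below, since our decompositions exist once the roots are inverted.)

Let $m^x\in M_Q^x$ denote the components of $m\in M$.
We put
\[
M^x = \{m^x\mid m\in M\},\qquad M_A = M\cap\bigoplus_{x\in A}M_Q^x,\qquad M^{[x]} = (M_{\le x})^x,
\]
and $\supp M = \{x\mid M_Q^x\ne0\}$.
Let $R_x$ be the right module $R$, regarded as an object with support $\{x\}$.
For $J\subset I$, summing the components in each $W_I$-coset gives a functor $\pi_{I,J,*}\colon{}_J\mathcal{C}\to\CI$.
We abbreviate $\mathcal{C} = {}_\emptyset\mathcal{C}$ and $\pi_* = \pi_{I,\emptyset,*}$.

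\subsection{Soergel bimodules}
Let $B_s = R\otimes_{R^s}R(1)\in\mathcal{C}$, with support $\{e,s\}$.
For a word $\ul{w} = (s_1,\dots,s_l)$ put
\[
B_{\ul{w}} = B_{s_1}\otimes\dots\otimes B_{s_l} = R\otimes_{R^{s_1}}\dots\otimes_{R^{s_l}}R(l),\qquad u_{\ul{w}} = 1\otimes\dots\otimes1.
\]
The lowest degree of $B_{\ul{w}}$ is $-l$, and the part of this degree is $\K u_{\ul{w}}$.
The category $\mathcal{S}\subset\mathcal{C}$ consists of the summands of finite sums of shifts of the $B_{\ul{w}}$.
We keep the standing assumption of the regular theory, \cite[Assumption~3.2]{Abe21}, which does not involve $I$.

\begin{assump}\label{ass}
If $s\ne t$ and $st$ has finite order $m$, then there is a morphism $B_{(s,t,\dots)}\to B_{(t,s,\dots)}$ of degree zero which sends $u_{(s,t,\dots)}$ to $u_{(t,s,\dots)}$.
Here both words have length $m$.
\end{assump}
It holds for the realizations in Sections~\ref{sec:parity} and~\ref{sec:hodge}; see \cite{AbeBS,Lib}.
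By Matsumoto's theorem it gives such a morphism between any two reduced words of an element of $W$.
We call these braid morphisms.
We need the following results on the regular case.

\begin{thm}[{\cite{Abe21}; see also \cite[\S2.4]{Abe23} with $S_0 = \emptyset$}]\label{thm:reg}
\begin{enumerate}
\item Let $M,N\in\mathcal{S}$ and let $A'\subset A\subset W$ be closed.
Then $N_A/N_{A'}$ is graded free, and every morphism $M\to N_A/N_{A'}$ lifts to $N_A$.
\item The split Grothendieck ring $[\mathcal{S}]$ is isomorphic to $\mathcal{H}$, with $[B_s]\mapsto H_s + v$ in the notation of \S\ref{ssec:hecke}.
\end{enumerate}
\end{thm}

The category $\mathcal{S}$ acts on $\CI$ by $M\otimes N = M\otimes_RN$, where $M_Q^x\otimes_QN_Q^w$ is placed in the component $x\cdot w$.
This action commutes with $\pi_{I,J,*}$.
We write $MB_s$ for $M\otimes B_s = M\otimes_{R^s}R(1)$.
Explicitly,
\begin{equation}\label{eq:comp}
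(MB_s)_Q\simeq M_Q\oplus M_Q,\quad m\otimes f\mapsto(mf,ms(f)),\qquad (MB_s)_Q^x = M_Q^x\oplus M_Q^{x\cdot s},
\end{equation}
where $Q$ acts on the second summand through $s$.
We have the usual morphisms
\begin{align*}
\mu&\colon MB_s\to M, & m\otimes f&\mapsto mf,\\
\tau&\colon MB_sB_s\to MB_s, & m\otimes f\otimes g&\mapsto m\otimes\partial_s(f)g,\\
\Delta&\colon MB_s\to MB_sB_s, & m\otimes f&\mapsto m\otimes1\otimes f,
\end{align*}
of degrees $1$, $-1$ and $-1$.

\begin{defn}
Let $\SI\subset\CI$ be the full subcategory of direct summands of the objects $\pi_*N$ with $N\in\mathcal{S}$.
\end{defn}
It is stable under the action of $\mathcal{S}$.
Its $\Hom$ spaces are finitely generated over $\K$, so it is Krull-Schmidt.
Put $E_{\ul{w}} = \pi_*B_{\ul{w}}$.
By iterating \eqref{eq:comp}, we write $(E_{\ul{w}})_Q$ as a sum of lines indexed by the subexpressions of $\ul{w}$.
The line of a subexpression with product $z$ lies in the component $\pi(z)$.
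The projection of $E_{\ul{w}}$ to each line is freely generated by the image of $u_{\ul{w}}$.

For each $x\in\IW$ fix a reduced word $\ul{x}$, and write $E_x = E_{\ul{x}}$ and $u_x = u_{\ul{x}}$.
Then $\supp E_x = \{y\in\IW\mid y\le x\}$.
Only the full subexpression has its product in $W_Ix$, so $(E_x)^x = u_x^xR$.
Define a morphism $q_x\colon E_x\to R_x$ by $m^x = u_x^xq_x(m)$.

\subsection{Duality}
For $M\in\SI$, the module $DM = \Hom_R^\bullet(M,R)$ is an object of $\CI$, with $(DM)_Q^x$ dual to $M_Q^x$.
A \emph{form} on $M$ is a symmetric $R$-bilinear map $M\times M\to R$ of degree zero for which the $M_Q^x$ are mutually orthogonal.
It is non-degenerate if it induces $M\simeq DM$.
A morphism $\varphi$ between objects with non-degenerate forms has an adjoint morphism $\varphi^*$ of the same degree.

Given a form on $M$, we always equip $MB_s$ with
\begin{equation}\label{eq:form}
\langle m\otimes f,m'\otimes f'\rangle = \partial_s(\langle m,m'\rangle)ff'.
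\end{equation}
Under \eqref{eq:comp} this reads $\langle(a,b),(a',b')\rangle = (\langle a,a'\rangle - s\langle b,b'\rangle)/\alpha_s$, so it is a form.
If $\{m_i\}$ and $\{m'_i\}$ are dual bases of $M$, then $\{m_i\otimes1,m_i\delta_s\otimes1\}$ and $\{-m'_is(\delta_s)\otimes1,m'_i\otimes1\}$ are dual bases of $MB_s$.
Thus non-degeneracy is preserved.

Starting from the multiplication on $R_e$, we get a non-degenerate form on every $E_{\ul{w}}$.
Hence $D$ preserves $\SI$.
For $\ul{x} = (s_1,\dots,s_l)$ we also get
\begin{equation}\label{eq:px}
\langle u_x^x,u_x^x\rangle = p_x^{-1},\qquad p_x = (-1)^l\prod_{i = 1}^ls_l\dotsm s_{i + 1}(\alpha_{s_i}).
\end{equation}

\subsection{Light leaves}
For $y\in\IW$ and $s\in S$, put $y(s,0) = \min\{y,y\cdot s\}$ and $y(s,1) = \max\{y,y\cdot s\}$.

\begin{lem}\label{lem:step}
Let $\epsilon\in\{0,1\}$ and $z = y(s,\epsilon)$.
There is a homogeneous morphism $\phi\colon E_zB_s\to E_y$ with $\phi(u_z\delta_s^\epsilon\otimes1) = u_y$.
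If $\epsilon = 1$, then $\phi(u_z\otimes1) = 0$.
\end{lem}
\begin{proof}
The last claim follows from the first, because $u_y$ has the lowest degree in $E_y$.
By composing with braid morphisms, we may change the reduced words of $y$ and $z$.

Suppose that $y\cdot s\ne y$.
Put $a = y(s,0)$ and use the word $(\ul{a},s)$ for $as$.
For $\epsilon = 0$ take the identity of $E_aB_s$ if $y = as$, and take $\mu$ if $y = a$.
For $\epsilon = 1$ precompose these morphisms with $\tau$.

Suppose that $y\cdot s = y$, so that $ys = ty$ with $t\in I$.
Let $\beta\colon B_{\ul{y}}\otimes B_s\to B_t\otimes B_{\ul{y}}$ be a braid morphism.
The support of $\pi_*B_t$ is $\{e\}$.
Hence $\eta\colon f\otimes g\mapsto\partial_t^\epsilon(f)g$ is a morphism $\pi_*B_t\to R_e$.
Put $\phi = (\eta\otimes\id)\circ\pi_*\beta$.
This proves the case $\epsilon = 0$.

For $\epsilon = 1$, degrees give $\phi(u_y\delta_s\otimes1) = cu_y$ with $c\in\K$, and it is enough to show that $c$ is a unit.
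The element $n = u_y\delta_s - y(\delta_s)u_y$ of $B_{\ul{y}}$ has zero components at $y$ and $ys$.
So does $n\otimes1\in B_{\ul{y}}\otimes B_s$.
These are the only elements of $W_Iy$ which are $\le ys$, and therefore $\phi(n\otimes1)^y = 0$.
Since $\beta$ is left $R$-linear, $\phi(y(\delta_s)u_y\otimes1) = \partial_t(y\delta_s)u_y$.
Thus $c = \partial_t(y\delta_s)$, and $c\alpha_t = (1 - t)y\delta_s = y\alpha_s$.
This element generates $y(1 - s)V = (1 - t)V = \K\alpha_t$, so $c\in\K^\times$.
\end{proof}

Fix a word $\ul{w} = (s_1,\dots,s_l)$ and $y\in\IW$.
For $\epsilon\in\{0,1\}^l$ define $y_l = y$ and $y_{i - 1} = y_i(s_i,\epsilon_i)$.
Let $\Lambda_y$ be the set of $\epsilon$ for which $y_0 = e$.
By \eqref{eq:comp} and induction on $l$, the rank of $(E_{\ul{w}})_Q^y$ is $\#\Lambda_y$.

For $\epsilon\in\Lambda_y$ define $L_i\colon E_{(s_1,\dots,s_i)}\to E_{y_i}$ by $L_0 = \id$ and $L_i = \phi\circ(L_{i - 1}\otimes\id)$, where $\phi$ is given by Lemma~\ref{lem:step} for $(y_i,s_i,\epsilon_i)$.
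Put $\LL_{y,\epsilon} = L_l$.
For any $\epsilon\in\{0,1\}^l$ put
\[
b_\epsilon = \delta_{s_1}^{\epsilon_1}\otimes\dots\otimes\delta_{s_l}^{\epsilon_l}\otimes1\in E_{\ul{w}}.
\]
Order $\{0,1\}^l$ lexicographically.
Applying Lemma~\ref{lem:step} up to the first place where $\epsilon$ and $\epsilon'$ differ, we find
\begin{equation}\label{eq:tri}
\LL_{y,\epsilon}(b_\epsilon) = u_y,\qquad\LL_{y,\epsilon}(b_{\epsilon'}) = 0\quad\text{if }\epsilon' < \epsilon.
\end{equation}

\begin{prop}\label{prop:stalk}
\begin{enumerate}
\item The $b_\epsilon^y$ with $\epsilon\in\Lambda_y$ form a basis of $(E_{\ul{w}})^y$, and the $q_y\circ\LL_{y,\epsilon}$ form a basis of its dual $\Hom^\bullet(E_{\ul{w}},R_y)$.
\item For $M\in\SI$, the module $M^y$ is graded free and every morphism $M\to R_y$ factors through $q_y$.
\end{enumerate}
\end{prop}
\begin{proof}
The $q_y\circ\LL_{y,\epsilon}$ define a map $(E_{\ul{w}})^y\to R^{\Lambda_y}$.
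By \eqref{eq:tri} it sends the $b_\epsilon^y$ to a basis.
It is injective because the source is torsion-free of rank $\#\Lambda_y$.
This gives (1).
The assertions in (2) pass to shifts, sums and summands, so they follow from (1).
\end{proof}

\subsection{Indecomposable objects}
\begin{lem}\label{lem:costalk}
Let $N\in\SI$, let $A\subset\IW$ be closed and let $x\in A$ be maximal.
\begin{enumerate}
\item We have $(N_A)^x = \{\psi(u_x)^x\mid\psi\in\Hom^\bullet(E_x,N)\}$.
In particular $N_A/N_{A\setminus\{x\}}\simeq(N_A)^x = N^{[x]}$.
\item The canonical pairing multiplied by $p_x$ is a perfect pairing $N^{[x]}\times(DN)^x\to R$.
Hence $N^{[x]}$ is graded free and $\grk N^{[x]} = v^{2\ell(x)}\ol{\grk(DN)^x}$, where $\ol{v} = v^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1)
The right hand side is a submodule of the left hand side, as $\supp E_x\subset A$.
For the other inclusion we may take $N = \pi_*N'$ with $N'\in\mathcal{S}$.
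List the elements $w_1,w_2,\dots$ of $W_Ix$ by increasing length.
The sets $A_i = \pi^{-1}(A\setminus\{x\})\cup\{w_1,\dots,w_i\}$ are closed, and the $N'_{A_i}$ go from $N_{A\setminus\{x\}}$ to $N_A$ in finitely many steps.
So it suffices to show that each homogeneous $n\in N'_{A_i}/N'_{A_{i - 1}}$ is represented by some $\psi(u_x)$.

Write $w_i = zx$ with $z\in W_I$, and take a reduced word $\ul{w} = (\ul{z},\ul{x})$ of $w_i$.
The quotient is supported at $w_i$.
Thus there is a morphism $B_{\ul{w}}\to R_{w_i}\to N'_{A_i}/N'_{A_{i - 1}}$ which sends $u_{\ul{w}}$ to $n$.
By Theorem~\ref{thm:reg} it lifts to $\psi'\colon B_{\ul{w}}\to N'_{A_i}$.
Since $\supp E_{\ul{z}} = \{e\}$, the map $1\mapsto u_{\ul{z}}$ is a morphism $R_e\to E_{\ul{z}}$ in $\CI$.
Tensoring it with $B_{\ul{x}}$ gives a morphism $E_x\to E_{\ul{w}}$ with $u_x\mapsto u_{\ul{w}}$.
Its composite with $\pi_*\psi'$ is the required $\psi$.

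(2)
As $DE_x\simeq E_x$, transposition $\psi\mapsto\psi^*$ is a bijection $\Hom^\bullet(E_x,N)\to\Hom^\bullet(DN,E_x)$.
For $n'\in DN$, \eqref{eq:px} gives
\begin{equation}\label{eq:pair}
p_x\langle\psi(u_x)^x,(n')^x\rangle = q_x(\psi^*(n')).
\end{equation}
By Proposition~\ref{prop:stalk}, the maps $q_x\circ\psi^*$ exhaust the dual of the free module $(DN)^x$.
By (1), the pairing therefore maps $N^{[x]}$ onto this dual.
This map is injective because the pairing is perfect over $Q$.
\end{proof}

It follows that $N/N_A$ is graded free for every closed $A$, being an iterated extension of modules $N^{[x]}$.

\begin{prop}\label{prop:hom}
For $M,N\in\SI$ and $A,x$ as above, there is an exact sequence
\[
0\to\Hom^\bullet(M,N_{A\setminus\{x\}})\to\Hom^\bullet(M,N_A)\to\Hom_R^\bullet(M^x,N^{[x]})\to0.
\]
\end{prop}
\begin{proof}
Only the surjectivity needs a proof.
Since $M^x$ is free, the last term is spanned by the maps $m\mapsto n\theta(m)$ with $n\in N^{[x]}$ and $\theta\in\Hom^\bullet(M,R_x)$.
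Write $\theta = q_x\circ\varphi$ by Proposition~\ref{prop:stalk}, and $n = \psi(u_x)^x$ by Lemma~\ref{lem:costalk}.
Then $\psi\circ\varphi$ is a lift.
\end{proof}

In a decomposition of $E_x$ into indecomposable objects, exactly one summand has $x$ in its support.
We denote it by $B(x)$.
It satisfies $B(x)^x\simeq R_x(\ell(x))$.
Moreover $DB(x)\simeq B(x)$, since $DE_x\simeq E_x$.

\begin{thm}\label{thm:class}
Every indecomposable object of $\SI$ is isomorphic to $B(x)(n)$ for a unique pair $(x,n)\in\IW\times\Z$.
\end{thm}
\begin{proof}
Let $M$ be indecomposable, $A$ the smallest closed set containing $\supp M$, and $x\in A$ maximal.
Then $M^{[x]} = M^x$ is non-zero and graded free, so it has a summand $B(x)(n)^x$ for some $n$.
By Proposition~\ref{prop:hom}, the inclusion and the projection lift to morphisms $B(x)(n)\to M\to B(x)(n)$.
Their composite maps to $1$ under the ring homomorphism $\End(B(x))\to\End(B(x)^x) = \K$.
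As $\End(B(x))$ is local, the composite is invertible.
Hence $M\simeq B(x)(n)$.
The support determines $x$, and then $M^x$ determines $n$.
\end{proof}

\subsection{Hecke algebras and spherical modules}\label{ssec:hecke}
The algebra $\mathcal{H}$ has the standard $\Z[v,v^{-1}]$-basis $\{H_w\}$, normalized by $(H_s - v^{-1})(H_s + v) = 0$.
Put $\ul{H}_s = H_s + v$.
The character $\triv_I$ sends $H_t$ to $v^{-1}$ for $t\in I$.
The module $\mathcal{M}_I$ has the basis $\bfm_x = 1\otimes H_x$ with $x\in\IW$, and
\begin{equation}\label{eq:act}
\bfm_x\ul{H}_s =
\begin{cases}
\bfm_{xs} + v\bfm_x & (x\cdot s > x),\\
\bfm_{xs} + v^{-1}\bfm_x & (x\cdot s < x),\\
(v + v^{-1})\bfm_x & (x\cdot s = x).
\end{cases}
\end{equation}
The bar involution of $\mathcal{M}_I$ is antilinear, fixes $\bfm_e$ and commutes with every $\ul{H}_s$.
The split Grothendieck group $[\SI]$, with $v[M] = [M(1)]$, is a right module over $[\mathcal{S}]\simeq\mathcal{H}$.
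Put
\[
h_x(M) = v^{-\ell(x)}\grk M^x,\qquad\ch(M) = \sum_{x\in\IW}h_x(M)\bfm_x.
\]

\begin{thm}\label{thm:cat}
\begin{enumerate}
\item The map $\ch\colon[\SI]\to\mathcal{M}_I$ is an isomorphism of right $\mathcal{H}$-modules, and $\ch(DM) = \ol{\ch(M)}$.
For $J\subset I$, the functor $\pi_{I,J,*}$ induces the natural projection $\mathcal{M}_J\to\mathcal{M}_I$.
\item For $M,N\in\SI$, the $R$-module $\Hom^\bullet(M,N)$ is graded free of graded rank $\sum_x\ol{h_x(M)h_x(DN)}$.
\end{enumerate}
\end{thm}
\begin{proof}
By \eqref{eq:act}, multiplying $\sum_yv^{-\ell(y)}g_y\bfm_y$ by $\ul{H}_s$ replaces $g_y$ with $vg_{y(s,0)} + v^{-1}g_{y(s,1)}$.
Thus for $\bfm_e\ul{H}_{s_1}\dotsm\ul{H}_{s_l}$ we have $g_y = \sum_{\epsilon\in\Lambda_y}v^{l - 2\sum_i\epsilon_i}$.
The degree of $b_\epsilon$ is $2\sum_i\epsilon_i - l$, so Proposition~\ref{prop:stalk} gives
\[
\ch(E_{\ul{w}}) = \bfm_e\ul{H}_{s_1}\dotsm\ul{H}_{s_l}.
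\]
By Theorem~\ref{thm:class} and unitriangularity, the $[E_x]$ form a basis of $[\SI]$ and the $\ch(E_x)$ form a basis of $\mathcal{M}_I$.
Hence $\ch$ is bijective.
The other claims in (1) may be checked on the objects $E_{\ul{w}}$, where they follow from the displayed formula.
For (2), apply Proposition~\ref{prop:hom} along a chain of closed sets and use Lemma~\ref{lem:costalk}~(2).
\end{proof}

\section{Parity sheaves}\label{sec:parity}
\subsection{General notation}
Let $G\supset B\supset T$ be a complex Kac-Moody group with its Borel subgroup and maximal torus, and let $(W,S)$ be its Weyl group.
We take $V = X^*(T)\otimes_{\Z}\K$, still with $\alpha_s\ne0$ and $\alpha_s^\vee$ onto.
Then $H_B^\bullet(\mathrm{pt}) = R$.

For any $I\subset S$, the space $\XI = P_I\backslash G$ is an ind-projective variety~\cite[Chapter~VII]{Kum}.
Its $B$-orbits $j_x\colon\XI_x\hookrightarrow\XI$ are indexed by $x\in\IW$.
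As a $T$-variety, $\XI_x$ is a representation whose weights are, up to sign, the roots occurring in \eqref{eq:px}.
So its equivariant Euler class is $\pm p_x$.
We denote its origin by $x$.
Put $X = {}_\emptyset X$.
We also write $\pi_{I,J}\colon{}_JX\to\XI$ and $\pi\colon X\to\XI$ for the projections.

All complexes are $B$-equivariant, constructible with coefficients in $\K$, and supported on finitely many orbits.
The projections are proper on such supports.
A complex $\cF$ is even if all $j_x^*\cF$ and $j_x^!\cF$ are finite sums of even shifts of the constant sheaf.
The category $\Parity_B(\XI)$ consists of the finite sums of shifts of even complexes~\cite{JMW}.
We write $*$ for convolution.

\subsection{Theorem}
The stabilizer in $T$ of a non-fixed point lies in the kernel of a real root, and real roots are invertible in $Q$.
So the localization theorem holds over $Q$ on every $T$-stable subvariety of $\XI$.
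In particular $\HI(\cF) = H_B^\bullet(\XI,\cF)$ comes with a decomposition
\[
\HI(\cF)\otimes_RQ = \bigoplus_{x\in\IW}H_T^\bullet(\{x\},\cF_x)\otimes_RQ.
\]

\begin{thm}\label{thm:equiv}
For every $I\subset S$, the functor $\HI$ is an equivalence $\Parity_B(\XI)\to\SI$.
There are natural isomorphisms
\begin{enumerate}
\item $\HI(\cF*\cG)\simeq\HI(\cF)\otimes{}_\emptyset\mathbb{H}(\cG)$ for $\cF\in\Parity_B(\XI)$ and $\cG\in\Parity_B(X)$,
\item $\HI\circ\pi_{I,J,*}\simeq\pi_{I,J,*}\circ{}_J\mathbb{H}$ for $J\subset I$.
\end{enumerate}
\end{thm}

We use the case $I = \emptyset$, which is contained in \cite[Theorem~3.1]{Abe23}.
There the isomorphism (1) is the K\"unneth map, and the Bott-Samelson parity complex $\mathcal{E}_{\ul{w}}$ is sent to $B_{\ul{w}}$.

\subsection{The functor $\HI$}
For a closed set $A$, let $i_A$ be the inclusion of the corresponding union of orbits, and put $\cG_A = i_{A*}i_A^!\cG$.
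If $\cF,\cG$ are parity complexes and $x\in A$ is maximal, then
\begin{equation}\label{eq:geomhom}
0\to\Hom^\bullet(\cF,\cG_{A\setminus\{x\}})\to\Hom^\bullet(\cF,\cG_A)\to\Hom^\bullet(j_x^*\cF,j_x^!\cG)\to0
\end{equation}
is exact (cf.\ \cite[Proposition~2.6]{JMW}).
Indeed, for even $\cF$ and $\cG$, induction on the number of orbits shows that all terms of the long exact sequence vanish in odd degrees.

\begin{lem}\label{lem:gen}
The objects of $\Parity_B(\XI)$ are exactly the summands of finite sums of shifts of the $\pi_*\mathcal{E}_{\ul{w}}$.
The functor $\HI$ takes values in $\SI$, and Theorem~\ref{thm:equiv} (1) and (2) hold.
\end{lem}
\begin{proof}
The fiber $\pi^{-1}(x)$ is paved by its intersections with the orbits $X_w$ for $w\in W_Ix$, which are affine spaces.
By proper base change, $\pi_*$ of an even complex has free stalk cohomology in even degrees only.
Its restriction to an orbit splits into shifts of the constant sheaf, since $H_B^\bullet(\XI_x)$ is even.
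Verdier duality gives the same for $j_x^!$.
So $\pi_*$ preserves parity complexes.

For $x\in\IW$, the complex $\pi_*\mathcal{E}_{\ul{x}}$ is supported on the closure of $\XI_x$ and restricts to $\K[\ell(x)]$ on $\XI_x$.
The proof of Theorem~\ref{thm:class}, with \eqref{eq:geomhom} in place of Proposition~\ref{prop:hom}, shows that every indecomposable parity complex is a summand of a shift of one of these (cf.\ \cite[Theorem~2.12]{JMW}).
This proves the first claim.

The two sides of (2) have the same underlying module.
The decompositions agree by proper base change and localization on the fibers of $\pi_{I,J}$.
In particular $\HI(\pi_*\mathcal{E}_{\ul{w}})\simeq E_{\ul{w}}$, so $\HI$ takes values in $\SI$.

The K\"unneth map $\HI(\cF)\otimes_R{}_\emptyset\mathbb{H}(\cG)\to\HI(\cF*\cG)$ is natural in $\cF$.
To see that it is an isomorphism in $\CI$, we may therefore take $\cF = \pi_*\cF'$ with $\cF'\in\Parity_B(X)$.
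Since $\pi$ is $G$-equivariant, $\cF*\cG\simeq\pi_*(\cF'*\cG)$.
The map is then obtained by applying $\pi_*$ to the isomorphism for $I = \emptyset$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:equiv}}
The first part of the next lemma is proved as in \cite[\S3.4]{Abe23}.

\begin{lem}\label{lem:geomstalk}
Let $\cF\in\Parity_B(\XI)$ and $M = \HI(\cF)$.
\begin{enumerate}
\item For closed $A$ we have $\HI(\cF_A) = M_A$.
If $x\in A$ is maximal, restriction identifies $M^{[x]}\simeq M_A/M_{A\setminus\{x\}}$ with $H_B^\bullet(\XI_x,j_x^!\cF)$.
\item Restriction identifies $M^x$ with $H_B^\bullet(\XI_x,j_x^*\cF)$.
\end{enumerate}
\end{lem}
\begin{proof}
We may take $\cF$ even.
Let $a$ be the inclusion of a locally closed union of orbits.
By induction on the number of orbits, $\HI(a_*a^!\cF)$ and $\HI(a_!a^*\cF)$ are free and even, and the long exact sequences of open-closed decompositions break into short ones.
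Thus, if $j$ is the open complement of $i_A$, we have exact sequences of free modules
\begin{gather*}
0\to\HI(\cF_A)\to M\to\HI(j_*j^*\cF)\to0,\\
0\to\HI(j_!j^*\cF)\to M\to\HI(i_{A*}i_A^*\cF)\to0.
\end{gather*}
Apply localization on the open part and on the closed part, respectively.
It shows that the two kernels are $M_A$ and $M_{\IW\setminus A}$.
This implies (1).

Put $F = H_B^\bullet(\XI_x,j_x^*\cF) = H_T^\bullet(\{x\},\cF_x)$.
It is free, and $M^x\subset F\subset M_Q^x$.
Take $A = \{y\mid y\not\ge x\}$.
Then $M_{\ge x} = \HI(j_!j^*\cF)$ maps onto $\HI(j_{x!}j_x^*\cF)$.
The image of the latter in $F$ is $F$ times the Euler class.
Hence $(M_{\ge x})^x = Fp_x$.

For $m\in M_{\ge x}$ and $n\in(DM)_{\le x}$ we have $\langle n^x,m^x\rangle = \langle n,m\rangle\in R$.
Lemma~\ref{lem:costalk}~(2), applied to $DM$, gives $m^x\in M^xp_x$.
Therefore $Fp_x\subset M^xp_x$, and $F = M^x$.
\end{proof}

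\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Let $M = \HI(\cF)$ and $N = \HI(\cG)$ for parity complexes $\cF,\cG$ on $\XI$.
By Lemma~\ref{lem:geomstalk}, taking cohomology maps \eqref{eq:geomhom} to the sequence of Proposition~\ref{prop:hom}.
The map on the last terms is bijective, because $j_x^*\cF$ and $j_x^!\cG$ are sums of shifts of the constant sheaf and $H_B^\bullet(\XI_x) = R$.
By induction, $\Hom^\bullet(\cF,\cG_A)\simeq\Hom^\bullet(M,N_A)$ for every finite closed $A$.
Taking $A$ large shows that $\HI$ is fully faithful.
Its image contains all $E_{\ul{w}}$, and idempotents split in $\Parity_B(\XI)$.
So it is essentially surjective.
\end{proof}

\section{Hodge theory}\label{sec:hodge}
\subsection{Notation}
Now $(W,S)$ is again arbitrary and $\K = \R$.
We take a realization in which $\{\alpha_s\}$ and $\{\alpha_s^\vee\}$ are linearly independent and $\langle\alpha_s^\vee,\alpha_t\rangle = -2\cos(\pi/m_{st})$, where $m_{st}$ is the order of $st$.
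One exists for every $(W,S)$; see \cite{Soe,EW14}.
We choose $\delta_s = \alpha_s/2$, so that $\delta_s^2\in R^s$.

Fix $\rho\in V$ with $\partial_s(\rho) = 0$ for $s\in I$ and $\partial_s(\rho) > 0$ for $s\notin I$.
Then $\rho\in R^{W_I}$.
Its left action commutes with all morphisms and is self-adjoint for all forms.
We write $\rho_x$ for the endomorphism $m\mapsto\rho m - mx^{-1}(\rho)$.
For $M\in\SI$ put $\ol{M} = M\otimes_R\R$.
Morphisms and forms descend to $\ol{M}$, and we keep their names.
Note that $\rho_x$ induces $\rho$ on $\ol{M}$.

Let $H$ be a finite-dimensional graded real vector space with a non-degenerate symmetric form of degree zero and a self-adjoint operator $L$ of degree two.
We say that $(H,L)$ satisfies hard Lefschetz if $L^k\colon H^{-k}\to H^k$ is injective, hence bijective, for all $k\ge1$.
An element $a\in H^{-k}$ with $k\ge0$ is primitive if $L^{k + 1}a = 0$.
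We say that $(H,L)$ satisfies $\HR(n)$ if it satisfies hard Lefschetz, all its degrees are congruent to $n$ modulo $2$, and
\[
(-1)^{(n - k)/2}\langle a,L^ka\rangle > 0\quad\text{for every non-zero primitive }a\in H^{-k}.
\]
Let $\Omega = \R[\delta]/(\delta^2)$, with $1$ in degree $-1$, $\delta$ in degree $1$, and $\langle1,\delta\rangle = 1$.
We use the following standard facts of linear algebra (cf.\ \cite[\S2]{EW14}).
\begin{enumerate}
\item[(L1)] $\HR(n)$ passes to orthogonal sums and to $L$-stable orthogonal summands.
Changing the sign of the form turns $\HR(n)$ into $\HR(n\pm2)$.
\item[(L2)] In a continuous family of forms and operators, $\HR(n)$ is an open condition.
If the family is connected and all members satisfy hard Lefschetz, then $\HR(n)$ holds for all members or for none.
\item[(L3)] If $(H,L)$ satisfies $\HR(n)$ and $\zeta > 0$, then $(H\otimes\Omega,L\otimes1 + \zeta\otimes\delta)$ satisfies $\HR(n + 1)$.
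\end{enumerate}

\subsection{Theorem}
For $x\in\IW$ there is a unique bar invariant element $\bfc_x = \sum_ym_{y,x}\bfm_y$ of $\mathcal{M}_I$ with $m_{x,x} = 1$ and $m_{y,x}\in v\Z[v]$ for $y\ne x$~\cite{Deo}.
These elements form the Kazhdan-Lusztig basis.

\begin{thm}\label{thm:hodge}
For every $I\subset S$ and $x\in\IW$, the following hold.
\begin{enumerate}
\item $\ch(B(x)) = \bfc_x$.
\item $B(x)$ has a non-degenerate form for which $(\ol{B(x)},\rho)$ satisfies $\HR(\ell(x))$.
\end{enumerate}
\end{thm}

Suppose that (1) holds for $y$ and $z$.
Then Theorem~\ref{thm:cat} gives
\begin{equation}\label{eq:schur}
\Hom(B(y),B(z)(k)) = 0\quad(k < 0),\qquad
\Hom(B(y),B(z)) = \begin{cases}\R & (y = z),\\0 & (y\ne z).\end{cases}
\end{equation}
In particular, a form on $B(y)$ is unique up to a scalar.

We call an object $P$ with a non-degenerate form \emph{polarized of weight $n$} if it is a sum of objects $B(y)$ without shifts and $(\ol{P},\rho)$ satisfies $\HR(n)$.
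Suppose that the theorem holds for all these $y$.
By \eqref{eq:schur}, the form is given by symmetric forms on the multiplicity spaces.
After diagonalizing them, $P$ is an orthogonal sum of objects $B(y)$, each polarized of weight $n$.

\subsection{Tensoring with $B_s$}
Fix $s\in S$ and write $\delta = \delta_s$.
Let $M\in\SI$ have a non-degenerate form.
From \eqref{eq:form} we get $\mu^*(m) = m\delta\otimes1 - m\otimes s(\delta)$.
For $\nu\in V$, the element $\nu - \partial_s(\nu)\delta$ is $s$-invariant.
Hence
\begin{equation}\label{eq:slide}
m\nu\otimes1 - m\otimes s(\nu) = \partial_s(\nu)\,\mu^*\mu(m\otimes1).
\end{equation}
A homogeneous basis of $M$ identifies $\ol{MB_s} = M\otimes_{R^s}\R(1)$ with $\ol{M}\otimes\Omega = \ol{M}\oplus\ol{M}\delta$.
Here $\mu^*(b) = b\delta$ and $\mu(a + b\delta) = a$.
So we have an exact sequence, natural in $M$,
\begin{equation}\label{eq:ses}
0\to\ol{M}\xrightarrow{\mu^*}\ol{MB_s}\xrightarrow{\mu}\ol{M}\to0.
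\end{equation}
Following \cite{EW14}, we deform $\rho$ to the operator $L_\zeta = \rho + \zeta\mu^*\mu$ on $\ol{MB_s}$, where $\zeta\ge0$.
It sends $m\otimes1$ to $(\rho m + \zeta m\delta)\otimes1$.
It is natural in $M$, and $\mu L_\zeta = \rho\mu$.

\begin{lem}\label{lem:large}
If $M$ is polarized of weight $n$, then $(\ol{MB_s},L_\zeta)$ satisfies $\HR(n + 1)$ for large $\zeta$.
\end{lem}
\begin{proof}
Under the above identification, there are a linear map $\theta$ and a bilinear form $\beta$ on $\ol{M}$, independent of $\zeta$, such that
\begin{align*}
L_\zeta(a + b\delta) & = \rho a + (\rho b + \zeta a + \theta a)\delta,\\
\langle a + b\delta,a' + b'\delta\rangle & = \langle a,b'\rangle + \langle b,a'\rangle + \beta(a,a').
\end{align*}
Pull both back along $a + b\delta\mapsto a + \zeta b\delta$, and divide the form by $\zeta$.
This replaces $(\zeta,\theta,\beta)$ with $(1,\theta/\zeta,\beta/\zeta)$.
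The limit for $\zeta\to\infty$ satisfies $\HR(n + 1)$ by (L3).
Now apply (L2).
\end{proof}

\begin{lem}\label{lem:descent}
Suppose that $y\cdot s\le y$, that $\ch(B(y)) = \bfc_y$, and that $M = B(y)$ is polarized of weight $n$.
\begin{enumerate}
\item There is a morphism $\kappa\colon MB_s\to M$ of degree $-1$ with $\kappa\mu^* = \id$, whose kernels on $MB_s$ and on $\ol{MB_s}$ are isotropic.
\item $(\ol{MB_s},L_\zeta)$ satisfies $\HR(n + 1)$ for all $\zeta > 0$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:act}, the $(v + v^{-1})$-eigenspace of $\ul{H}_s$ in $\mathcal{M}_I$ has a basis consisting of the $\bfm_z$ with $z\cdot s = z$ and the $\bfm_z + v\bfm_{zs}$ with $z\cdot s < z$.
The bar involution preserves this space and is unitriangular in this basis.
The Kazhdan-Lusztig construction inside this space, together with the uniqueness of $\bfc_y$, shows that $\bfc_y\ul{H}_s = (v + v^{-1})\bfc_y$.
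By Theorem~\ref{thm:cat}, $MB_s\simeq M(1)\oplus M(-1)$.

Let $\kappa$ be the projection to $M(-1)$ and put $\partial(m) = \kappa(m\otimes1)$.
This operator on $M$ is $R^s$-linear, has degree $-2$ and commutes with $\rho$.
By \eqref{eq:schur}, $\kappa\mu^*$ is a scalar $c$.
This means $\partial(m\delta) = \partial(m)s(\delta) + cm$, and so
\[
\partial(mf) = \partial(m)s(f) + cm\partial_s(f)\qquad(f\in R).
\]
Suppose that $c = 0$.
Then the image of $\partial$ is an $R$-submodule, so it equals the image $M$ of $\kappa$.
Moreover $\partial$ descends to $\ol{M}$.
But a non-zero finite-dimensional graded space has no surjective operator of degree $-2$.
Hence $c\ne0$, and we rescale $\kappa$ so that $c = 1$.

The morphism $\kappa\circ(\kappa\otimes\id)\circ\Delta\colon MB_s\to M$ has degree $-3$, so it vanishes by \eqref{eq:schur}.
It sends $m\otimes1$ to $\partial^2(m)$, and therefore $\partial^2 = 0$.
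Put $N = \Ker\partial$, a $\rho$-stable $R^s$-submodule.
We have $\partial(a\delta) = a$ for $a\in N$, and $m - \partial(m)\delta\in N$ for $m\in M$.
Thus
\[
M = N\oplus N\delta\simeq N\otimes_{R^s}R.
\]

Define $\sigma\colon M\to M$ by $\sigma(af) = as(f)$ for $a\in N$ and $f\in R$.
Then
\[
\sigma(m) = m - \partial(m)\alpha_s = \kappa(m\delta\otimes1 - m\otimes\delta).
\]
Under \eqref{eq:comp}, the argument of $\kappa$ is $(0,m\alpha_s)$.
So $\sigma$ maps $M_Q^z$ to $M_Q^{z\cdot s}$, and $(m,m')\mapsto s\langle\sigma m,\sigma m'\rangle$ is a form on $M$.
It is a multiple of the given form and agrees with it on $\ol{M}$.
Hence the two are equal, and $\langle N,N\rangle\subset R^s$.

Now \eqref{eq:form} gives $\langle af\otimes1,a'f'\otimes1\rangle = \langle a,a'\rangle\partial_s(ff')$ for $a,a'\in N$.
The kernel of $\kappa$ on $(N\oplus N\delta)\otimes_{R^s}R$ is $N\otimes_{R^s}R$, which is isotropic by this formula.
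As $\kappa$ is split surjective, its kernel on $\ol{MB_s}$ is the image of this module.
This proves (1).
The same formula shows that $\ol{MB_s}\simeq(N\otimes_{R^s}\R)\otimes\Omega\simeq\ol{M}\otimes\Omega$ is an isometry.
It takes $L_\zeta$ to $\rho\otimes1 + \zeta\otimes\delta$, so (2) follows from (L3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hodge}}
Together with (1) and (2) we prove two more statements, in which $B(x)$ carries the form from (2).
\begin{enumerate}
\item[(3)] There are a polarized object $P$ of weight $\ell(x) - 1$, whose summands $B(y)$ satisfy $\ell(y) < \ell(x)$, and a morphism $d\colon B(x)\to P$ of degree one such that $d^*d = \rho_x$ and $d\colon\ol{B(x)}\to\ol{P}$ is injective in negative degrees.
\item[(4)] If $x\cdot s > x$, then $B(x)B_s$ is a sum of objects $B(y)$ with $y\le xs$, without shifts.
Moreover $(\ol{B(x)B_s},L_\zeta)$ satisfies $\HR(\ell(x) + 1)$ for all $\zeta\ge0$.
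\end{enumerate}
For $I = \emptyset$, a factorization as in (3) appears in \cite{EW14,Wil16}, where $d$ comes from the first differential of a Rouquier complex.

For $x = e$, statements (1)--(3) hold with $P = 0$.
Assume (1)--(3) in lengths at most $n$, and (4) in lengths less than $n$.
Let $\ell(x) = n$ and $x\cdot s > x$.
We prove (4) for $(x,s)$ and (1)--(3) for $xs$.
This completes the induction, since every element of $\IW$ of length $n + 1$ is such an $xs$.

Put $M = B(x)$ and $C = MB_s$, and take $d\colon M\to P$ from (3).
Decompose $P = P'\oplus P''$ orthogonally, where the summands $B(y)$ of $P'$ have $y\cdot s > y$ and those of $P''$ have $y\cdot s\le y$.
Write $d = (d',d'')$.
By (4) and (L1), $(\ol{P'B_s},L_\zeta)$ satisfies $\HR(n)$ for $\zeta\ge0$.
By Lemma~\ref{lem:descent}, $(\ol{P''B_s},L_\zeta)$ satisfies $\HR(n)$ for $\zeta > 0$.
Let $\kappa\colon P''B_s\to P''$ be the sum of the morphisms given by that lemma.

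\subsubsection*{Step 1: a factorization of $L_\zeta$}
We claim that $\lambda = \partial_s(x^{-1}\rho) = \langle x\alpha_s^\vee,\rho\rangle$ is positive.
As $xs > x$, the coroot $x\alpha_s^\vee$ is positive, so $\lambda\ge0$.
If $\lambda = 0$, then $\alpha_s^\vee$ is a non-negative combination of the positive coroots $x^{-1}\alpha_t^\vee$ with $t\in I$.
It then equals one of them.
This gives $xs = tx$, contrary to $x\cdot s > x$.

From $d^*d = \rho_x$ and \eqref{eq:slide} with $\nu = x^{-1}\rho$, we get $\rho_{xs} = (d\otimes\id)^*(d\otimes\id) + \lambda\mu^*\mu$ on $C$.
Put
\[
f_\zeta = (d'\otimes\id,\sqrt{\lambda + \zeta}\,\mu)\colon C\to P'B_s\oplus M,\qquad g = d''\otimes\id\colon C\to P''B_s.
\]
Then
\begin{equation}\label{eq:factor}
\rho_{xs} = f_0^*f_0 + g^*g\quad\text{on }C,\qquad L_\zeta = f_\zeta^*f_\zeta + g^*g\quad\text{on }\ol{C}.
\end{equation}
Let $L_\zeta$ act on $\ol{M}$ as $\rho$.
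Then the reductions of $f_\zeta$ and $g$ commute with $L_\zeta$, and $\ol{P'B_s}\oplus\ol{M}$ satisfies $\HR(n)$ for all $\zeta\ge0$.
We also have
\begin{equation}\label{eq:inj}
\text{if $a\in\ol{C}$ has negative degree, $f_\zeta a = 0$ and $\kappa ga = 0$, then $a = 0$.}
\end{equation}
Indeed $\mu a = 0$, so $a = \mu^*b$ with $b\in\ol{M}$ of negative degree by \eqref{eq:ses}.
Then $\mu^*d'b = (d'\otimes\id)a = 0$, so $d'b = 0$.
Also $d''b = \kappa\mu^*d''b = \kappa ga = 0$.
Hence $b = 0$ by (3).

\subsubsection*{Step 2: hard Lefschetz and Hodge-Riemann for $C$}
Let $k\ge1$, and let $a\in\ol{C}$ of degree $-k$ satisfy $L_\zeta^ka = 0$.
Then $f_\zeta a$ and $ga$ are primitive of degree $-(k - 1)$.
By \eqref{eq:factor},
\begin{equation}\label{eq:zero}
0 = \langle a,L_\zeta^ka\rangle = \langle f_\zeta a,L_\zeta^{k - 1}f_\zeta a\rangle + \langle ga,L_\zeta^{k - 1}ga\rangle.
\end{equation}
If $\zeta > 0$, both targets satisfy $\HR(n)$.
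So $f_\zeta a = 0$ and $ga = 0$.

If $\zeta = 0$, then $\kappa ga\in\ol{P''}$ has degree $-k$ and is killed by $\rho^k$.
Hard Lefschetz for $\ol{P''}$ gives $\kappa ga = 0$.
Thus $ga$ and $\rho^{k - 1}ga$ lie in the isotropic space $\Ker\kappa$, and the last term of \eqref{eq:zero} vanishes.
Now $\HR(n)$ gives $f_0a = 0$.

In both cases $a = 0$ by \eqref{eq:inj}.
Hence $(\ol{C},L_\zeta)$ satisfies hard Lefschetz for all $\zeta\ge0$.
By Lemma~\ref{lem:large} and (L2), it satisfies $\HR(n + 1)$ for all $\zeta\ge0$.

\subsubsection*{Step 3: the decomposition of $C$}
This is the embedding argument of \cite{EW14}.
The element $\ch(C) = \bfc_x\ul{H}_s$ is bar invariant, and $h_y(C)\in\Z[v]$ for all $y$ by \eqref{eq:act}.
Hence
\[
\ch(C) = \bfc_{xs} + \sum_{y < xs}a_y\bfc_y,
\]
where $a_y$ is the constant term of $h_y(C)$.
Fix $y < xs$ and put $l = \ell(y)\le n$ and $K = \Hom(B(y),C) = \Hom(B(y),C_{\le y})$.
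Choose $u\in B(y)$ of degree $-l$ such that $u^y$ generates $B(y)^y$.

For $z < y$, the graded rank of $\Hom_R^\bullet(B(y)^z,C^{[z]})$ is $\ol{m_{z,y}h_z(C)}\in v^{-1}\Z[v^{-1}]$.
So this module vanishes in degree zero.
By Proposition~\ref{prop:hom}, the map $\varphi\mapsto\varphi(u)^y$ identifies $K$ with the part of degree $-l$ of $C^{[y]}$.
Since $\grk C^{[y]} = v^l\ol{h_y(C)}$, this part has dimension $a_y$ and injects into $\ol{C^{[y]}}$.
Moreover $\ol{C_{\le y}}\to\ol{C}$ is injective, because $C/C_{\le y}$ is free.
Therefore $\varphi(u)$ is non-zero in $\ol{C}$ whenever $0\ne\varphi\in K$.

The degrees of $\ol{B(y)}\subset\ol{E_y}$ are at most $l$, so $\varphi(u)$ is primitive for $\rho$.
By Step 2,
\[
0\ne\langle\varphi(u),\rho^l\varphi(u)\rangle = \langle\varphi^*\varphi(u),\rho^lu\rangle.
\]
Thus the bilinear form $(\varphi,\psi)\mapsto\varphi^*\psi\in\End(B(y)) = \R$ on $K$ is anisotropic, hence non-degenerate.
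So $B(y)^{\oplus a_y}$ is a summand of $C$.

By the Krull-Schmidt property, $C\simeq C'\oplus\bigoplus_{y < xs}B(y)^{\oplus a_y}$ with $\ch(C') = \bfc_{xs}$.
Theorem~\ref{thm:cat} gives $\End(C') = \R$, and so $C'\simeq B(xs)$ by Theorem~\ref{thm:class}.
This proves (1) for $xs$ and completes the proof of (4) for $(x,s)$.

\subsubsection*{Step 4: statements (2) and (3) for $xs$}
Let $\iota\colon B(xs)\to C$ be the inclusion.
By \eqref{eq:schur}, its image is orthogonal to the other summands.
So the form of $C$ restricts to a non-degenerate form on $B(xs)$, and (2) follows from Step 2 and (L1).

The morphism $\kappa g\iota\colon B(xs)\to P''$ has degree zero, so it vanishes by \eqref{eq:schur}.
The image of $g\iota$ is therefore isotropic, and \eqref{eq:factor} gives $(f_0\iota)^*(f_0\iota) = \rho_{xs}$.
By \eqref{eq:inj}, $f_0\iota$ is injective on $\ol{B(xs)}$ in negative degrees.
By (4) in lengths less than $n$, its target $P'B_s\oplus M$ is polarized of weight $n$, with summands $B(y)$ such that $\ell(y)\le n$.
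Hence $f_0\iota$ satisfies (3).
\qed

\subsection{Applications}
\begin{cor}\label{cor:pos}
Let $(W,S)$ and $I\subset S$ be arbitrary.
\begin{enumerate}
\item We have $m_{y,x}\in\Z_{\ge0}[v]$ for all $x,y\in\IW$.
\item Each Kazhdan-Lusztig basis element of $\mathcal{H}$ acts on the basis $\{\bfc_x\}$ with coefficients in $\Z_{\ge0}[v,v^{-1}]$.
\item For $J\subset I$, the matrix of $\mathcal{M}_J\to\mathcal{M}_I$ in the Kazhdan-Lusztig bases has entries in $\Z_{\ge0}[v,v^{-1}]$.
\end{enumerate}
\end{cor}
\begin{proof}
We have $m_{y,x} = v^{-\ell(y)}\grk B(x)^y$, which gives (1).
For (2) and (3), apply Theorem~\ref{thm:hodge} to $\emptyset$, $J$ and $I$.
The coefficients are then the graded multiplicities of indecomposable summands in a tensor product and in a push-forward, by Theorem~\ref{thm:cat}.
\end{proof}

The next statement is \cite[Theorem~A]{BE} for crystallographic $W$.
For general $W$ and $I = \emptyset$ it is due to Melvin-Slofstra (see \cite[\S8.2]{BP}) and Patimo~\cite{Pat2}.
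The parabolic case was anticipated in \cite{BGH}.
We follow the argument of \cite{BE}, with a substitute for the cohomology of a Schubert variety modeled on \cite{Pat2}.

\begin{cor}\label{cor:top}
Let $x\in\IW$, and let $n_i$ be the number of $y\in\IW$ with $y\le x$ and $\ell(y) = i$.
Then $n_i\le n_j$ whenever $i\le j\le\ell(x) - i$.
\end{cor}
\begin{proof}
Put $E = E_x$, $u = u_x$ and $Z = E\cap\bigoplus_{y\le x}u^yQ$.
Then $Z$ is $\rho$-stable, $E/Z$ is torsion-free, and the rank of $Z$ is $\#\{y\in\IW\mid y\le x\}$.

Consider the light leaves for the word $\ul{x}$.
By \eqref{eq:pair} and Proposition~\ref{prop:stalk}, the $y$-components of the elements $\LL_{y,\epsilon}^*(u_y)\in E_{\le y}$ with $\epsilon\in\Lambda_y$ form a basis of $E^{[y]}$.
As $y$ varies, these elements therefore form a basis of $E$.
Let $\{z_{y,\epsilon}\}$ be the dual basis with respect to the form.

If $\epsilon\ne0$, then $\LL_{y,\epsilon}$ kills $u = b_0$ by \eqref{eq:tri}.
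So it kills each component of $u$, and hence $Z$.
Thus $Z$ lies in the span of the $z_{y,0}$ with $0\in\Lambda_y$.
Comparing ranks, we find that $0\in\Lambda_y$ for all $y\le x$ and that $Z = \bigoplus_{y\le x}z_{y,0}R$.
The degree of $\LL_{y,0}$ is $\ell(x) - \ell(y)$, so the degree of $z_{y,0}$ is $2\ell(y) - \ell(x)$.

An idempotent of $E$ with image $B(x)$ preserves the line $\R u$ and fixes $u^x$.
So it fixes $u$, and hence it fixes $Z$ pointwise.
Therefore $\ol{Z}$ is a $\rho$-stable subspace of $\ol{B(x)}$, of dimension $n_i$ in degree $2i - \ell(x)$.
By hard Lefschetz, $\rho^{j - i}$ is injective in this degree if $0\le j - i\le\ell(x) - 2i$.
\end{proof}

\end{document}
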